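\documentclass[11pt]{article}

\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\norm}[1]{\|#1\|}

\title{Energy bounds are open and generic in symplectic four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Stretching the neck along a hypersurface of a symplectic manifold requires an a priori bound on the energy of pseudoholomorphic curves. The usual source of this bound is stability, which is neither an open nor a generic property. We prove that in any symplectic four-manifold the bound holds for a $C^1$-open and $C^2$-dense set of closed hypersurfaces. Along these hypersurfaces, curves of bounded area and genus break on closed characteristics, and every feral curve has finite energy. In particular, any hypersurface is a $C^2$-limit of non-degenerate ones with these properties. The proof replaces stability by a dynamical condition on almost closed orbits. This condition implies the bound in all dimensions, and we obtain it in dimension four by inserting small shears at three different scales.
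\end{abstract}

\tableofcontents

\section{Introduction}

A closed cooriented hypersurface $M$ in a symplectic manifold $(W,\Omega)$ carries the two-form $\omega=\Omega|_M$. The kernel of $\omega$ is the characteristic foliation, whose leaves are the trajectories of any Hamiltonian having $M$ as a regular level. One of the main ways of relating these trajectories to the topology of $W$ is to stretch the neck along $M$. One inserts a long cylinder $[-R,R]\times M$ and follows closed pseudoholomorphic curves as $R$ grows. Symplectic field theory \cite{EGH,BEHWZ,CM} is based on the fact that these curves break along closed characteristics, and this in turn rests on a bound for their Hofer energy that does not depend on $R$.

The bound comes from Stokes' theorem when $M$ is stable \cite{HZ,CV}, that is, when some one-form $\lambda$ is positive on the characteristic direction and satisfies $\ker\omega\subset\ker d\lambda$. For a general hypersurface the picture is very different. Fish and Hofer \cite{FH} developed a theory of curves in that setting, which was pursued in \cite{Pr1,Pr2,CGP}. Their \emph{feral} curves have finite action and finite topology, but they can have infinite energy, and their ends are only known to accumulate on invariant sets. Stretching all the levels near $M$ at once detects closed orbits on almost every level \cite{FH3,Pr2}, but it does not bound the energy in a neck around a fixed hypersurface.

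\subsection{Energy bounds are open and generic.}

Stability is a fragile hypothesis. Cieliebak, Frauenfelder and Paternain \cite{CFP} found stable hypersurfaces in dimension six that become unstable after a generic perturbation. Cardona \cite{C} proved that in dimension four this happens in every stable isotopy class. There are also whole open sets of unstable hypersurfaces, in some four-manifolds and in all symplectic manifolds of dimension at least eight \cite{CG}. As pointed out in \cite{C}, this is a problem even if one starts from a stable hypersurface. One would like all its closed characteristics to be non-degenerate, and the generic perturbation that achieves this may destroy stability. The known substitutes in dimension four are Morse--Bott approximations \cite{CV} and perturbations that are non-degenerate up to a given period \cite{HT}. Both apply only to stable hypersurfaces. For the dynamics near such hypersurfaces, see \cite{CEP}.

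We show that in dimension four the estimate for which stability is used is open and dense, even though stability is not. Denote by $\mathcal{HS}(W)$ the space of smooth closed cooriented hypersurfaces, and by $a$ the first coordinate in $\R\times M$. The \emph{action} of a curve $u$ in $\R\times M$ is $\int u^*\omega$. Its \emph{energy} is the supremum of its areas in the slabs $[c,c+1]\times M$, and its \emph{slice} at the level $c$ is the projection to $M$ of its intersection with $\{a=c\}$. Cylindrical almost complex structures and their stretchings are recalled in Section \ref{ss:curves}.

\begin{theorem}\label{thm:main}
Let $(W,\Omega)$ be a symplectic four-manifold. There is a $C^1$-open and $C^2$-dense set $\mathcal U\subset\mathcal{HS}(W)$ such that the following holds for each $M\in\mathcal U$ and each cylindrical almost complex structure $J$ on $\R\times M$.
\begin{itemize}
\item[(a)] Given $E,g$ and $\varepsilon>0$, there are constants $L=L(E,g)$ and $n=n(E,g,\varepsilon)$ with the following property. Let $u$ be a closed connected curve in $W$, of genus at most $g$ and symplectic area at most $E$, which is holomorphic for a stretching of $J$ of any length. Then the energy of $u$ in the neck is at most $L$. Outside of $n$ intervals of length one, each slice of $u$ is a union of loops of total period at most $L$ that are $\varepsilon$-close in the $C^1$-topology to closed characteristics.
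\item[(b)] Every proper $J$-holomorphic curve in $\R\times M$ with finite action and finite topology has finite energy. As $|c|\to\infty$, its slices approach closed characteristics of bounded period.
\end{itemize}
\end{theorem}

Closed characteristics are allowed to be multiply covered. By (a) and the compactness theorem of \cite{FH2}, any sequence of translates of such curves that stays far from the ends of the neck has a subsequence converging to a possibly empty nodal curve of finite energy. Since non-degenerate hypersurfaces are $C^\infty$-dense \cite{Rob}, we obtain the following consequence.

\begin{corollary}\label{cor:nondeg}
Every closed cooriented hypersurface in a symplectic four-manifold, stable or not, is a $C^2$-limit of non-degenerate hypersurfaces satisfying (a) and (b). For these, the slices of each end of a curve as in (b) converge to a single closed characteristic.
\end{corollary}

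The set $\mathcal U$ goes well beyond stable hypersurfaces. For instance, the obstructions built in \cite{C} persist under $C^2$-perturbations, so $\mathcal U$ contains $C^\infty$-open sets whose generic element is unstable. Let us also state the limits of the result. We prove the energy bound and the breaking along closed characteristics, but we do not discuss the finer structure of holomorphic buildings, such as decorations or gluing. We do not know whether the hypersurfaces satisfying (a) are $C^\infty$-dense, or whether they are $C^2$-dense in higher dimensions.

\subsection{Rigidity of periods.}

Stability is replaced by a condition on the characteristic flow alone. Fix a Riemannian metric on $M$, a vector field $X$ spanning $\ker\omega$, and a one-form $\lambda$ with $\lambda(X)=1$.

\begin{defi}\label{def:rigid}
An \textbf{$\varepsilon$-loop} of $X$ is a $C^1$ map $c:\R/\ell\Z\to M$ with $\lambda(\dot c)=1$ and $|\dot c-X|\le\varepsilon$. We call $\ell$ its period. We say that $X$ is \textbf{period-rigid} if there are $\varepsilon,C>0$ such that the periods of any two loops that are homotopic through $\varepsilon$-loops differ by a factor of at most $C$.
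\end{defi}

Homotopies are continuous in the $C^1$-topology, and the period may vary along them. The condition is a uniform way of excluding the ``blue sky catastrophe'' of Palis and Pugh \cite{PP}, in which the period of a closed orbit becomes infinite along a family. It depends only on the foliation, so we also apply the term to $M$. Theorem \ref{thm:main} follows from the next two statements.

\begin{theorem}\label{thm:energy}
In a symplectic manifold of any dimension, every period-rigid hypersurface satisfies (a) and (b).
\end{theorem}

\begin{theorem}\label{thm:dense}
In a symplectic four-manifold, period-rigid hypersurfaces form a $C^1$-open and $C^2$-dense subset of $\mathcal{HS}(W)$.
\end{theorem}

\subsection{Outline of the proof.}

For Theorem \ref{thm:energy}, we have to bound the total period of the slices of a curve. We show that, away from a bounded number of levels, the curve consists of annuli of small action. On such an annulus, a comparison of $a$ with a harmonic function shows that the slices are $\varepsilon$-loops, no matter how long they are. This plays the role of the local area bounds of \cite{FH,CGP}. Period-rigidity then controls the slices between consecutive exceptional levels, however far apart these are, and Gronwall's inequality takes us across each exceptional level.

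For Theorem \ref{thm:dense}, we perturb the flow so that an almost closed orbit cannot slide sideways by more than a small distance. A homotopy of loops traces a path in each transversal, so it suffices that every path of a certain size grows under the flow, forwards or backwards. This is a single-scale version of continuum-wise expansivity \cite{Ka}. We produce the growth with pairs of rapidly oscillating shears, in the spirit of the anti-integrable limit \cite{AA}. The key fact is Lemma \ref{lem:steer}, which says that these shears spread paths regardless of the linear map that acts between two consecutive pairs. As in the $C^1$-closing lemma \cite{PR}, the shears become $C^1$-small when they are distributed along tall flow boxes, and we place these boxes by adapting the topological towers of Bonatti and Crovisier \cite{BC}.

Two difficulties remain. First, closed orbits of short period lie in no tall flow box. We turn the elliptic ones into pronged singularities of a Lipschitz vector field, which is smoothed only at the very end. Second, the shears must be cut off near the boundary of each box, and an orbit grazing that boundary receives a partial shear that could undo the previous one. We therefore use three families of boxes with three very different scales. By general position, each orbit avoids the boundaries of one family. At the scale of that family, the shears of the other two are either negligible or almost linear.

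\paragraph{Organization of this paper.} Section \ref{s:pre} fixes the setting, and Section \ref{s:energy} proves Theorem \ref{thm:energy}. Section \ref{s:shears} contains the planar lemma on shears, and Section \ref{s:towers} constructs the towers. Theorems \ref{thm:dense} and \ref{thm:main} are proved in Section \ref{s:final}. The appendix describes the necks that we use.

\section{Preliminaries}\label{s:pre}

We describe here the hypersurfaces close to a given one, and collect the basic estimates for curves in $\R\times M$.

\subsection{Hypersurfaces as graphs}

Let $M,\omega,X,\lambda$ be as above and put $\xi=\ker\lambda$. A neighborhood of $M$ in $W$ is symplectomorphic to a collar $(-\nu_0,\nu_0)\times M$ with the form $\omega+d(\nu\lambda)$, where $\nu$ is the first coordinate. Hypersurfaces that are $C^k$-close to $M$ are graphs of $C^k$-small functions $h$. The graph of $h$ carries the form $\omega_h=\omega+d(h\lambda)$, whose kernel is spanned by the vector field $X_h$ defined by
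\begin{equation}\label{eq:Xh}
\lambda(X_h)=1,\qquad \iota_{X_h}(\omega+h\,d\lambda)|_\xi=dh|_\xi .
\end{equation}
We will also use functions of class $C^{1,1}$, meaning that $dh$ is Lipschitz. If $h$ is small in that class, then $X_h-X$ has small Lipschitz norm. Definition \ref{def:rigid} makes sense for these vector fields.

\begin{lemma}\label{lem:open}
If $X_h$ is period-rigid, then so is $X_{h'}$ for every $h'$ that is sufficiently $C^1$-close to $h$.
\end{lemma}

\begin{proof}
By \eqref{eq:Xh} we can assume that $|X_{h'}-X_h|\le\varepsilon/2$. Every $\varepsilon/2$-loop of $X_{h'}$ is then an $\varepsilon$-loop of $X_h$.
\end{proof}

We call $M$ \emph{non-degenerate} if no linearized return map of a closed characteristic has a root of unity as an eigenvalue.

\subsection{Pseudoholomorphic curves and neck stretching}\label{ss:curves}

An almost complex structure $J$ on $\R\times M$ is \emph{cylindrical} if it is translation invariant, satisfies $J\partial_a=X$, and restricts on $\xi$ to an $\omega$-compatible complex structure. Put $\sigma=da\wedge\lambda+\omega$, and use the metric $\sigma(\cdot,J\cdot)$. All our curves are non-constant on each component. For a $J$-holomorphic curve $u$, the area form is $u^*\sigma$, and $0\le u^*\omega\le u^*\sigma$. Since $d\lambda$ vanishes on the plane spanned by $\partial_a$ and $X$, there is a constant $C_0$ such that
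\begin{equation}\label{eq:dl}
|u^*d\lambda|\le C_0\,(u^*\omega)^{1/2}(u^*\sigma)^{1/2}\le C_0\,u^*\sigma .
\end{equation}
We write $a$ for $a\circ u$ as well. If $u$ is proper and $c$ is a regular value of $a$, put $\ell(c)=\int_{a=c}u^*\lambda\ge0$. The area of $u$ in $[c,c']\times M$ is the sum of its action there and $\int_c^{c'}\ell$. Hence, for curves of finite action, a bound on $\ell$ gives a bound on the energy. If the action is at most $E$, then Stokes' theorem, \eqref{eq:dl} and Gronwall's inequality give
\begin{equation}\label{eq:gron}
\ell(c')\le(\ell(c)+C_0E)\,e^{C_0|c'-c|}
\end{equation}
for any two regular values $c,c'$.

We will use the monotonicity lemma \cite{Si}. It states that a curve which passes through the center of a ball of radius $r\le1$, and has no boundary inside the ball, has area at least $\mathrm{const}\cdot r^2$ there. The next lemma is a form of the action threshold of \cite{FH}.

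\begin{lemma}\label{lem:tip}
There is $\hbar>0$ such that the following holds. If $K$ is a compact component of $\{a\ge c\}$, disjoint from the boundary of the curve, and $\max_Ka\ge c+\frac12$, then $\int_Ku^*\omega\ge\hbar$. The symmetric statement holds for $\{a\le c\}$.
\end{lemma}

\begin{proof}
Let $m=\max_Ka$, and fix $r\le\frac14$ with $C_0r\le\frac12$. Choose a regular value $c'\in[m-r,m-r/2]$, and let $K'\subset K$ be a component of $\{a\ge c'\}$ on which $m$ is attained. By Stokes' theorem and \eqref{eq:dl},
$$\int_{K'}u^*(da\wedge\lambda)=-\int_{K'}(a-c')\,u^*d\lambda\le\frac12\int_{K'}u^*\sigma .$$
So the action of $K'$ is at least half of its area, which is bounded below by monotonicity.
\end{proof}

Lemma \ref{lem:neck} in the appendix embeds necks $[-R,R]\times M$ in the collar for arbitrarily large $R$, in such a way that $\Omega$ tames $J$. A \emph{stretching} of $J$ is an $\Omega$-tame almost complex structure on $W$ that equals $J$ on one of these necks. By the same lemma, a closed curve of symplectic area at most $E$ for a stretching satisfies
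\begin{equation}\label{eq:neck}
\int_{|a|\le R}u^*\omega\le 2E,\qquad \int_{R-3\le|a|\le R}u^*\sigma\le C_1E,
\end{equation}
where $C_1$ does not depend on $R$.

\section{Energy bounds from rigid periods}\label{s:energy}

In this section we prove Theorem \ref{thm:energy}. The dimension of $M$ is arbitrary, and $J$ is a fixed cylindrical structure.

\subsection{Annuli of small action}

The point of the following lemma is that it assumes no bound on the area.

\begin{lemma}\label{lem:annulus}
For every $\varepsilon>0$ there is $e>0$ with the following property. Let $u:S\to\R\times M$ be a $J$-holomorphic compact annulus with $|a|\le7$. Assume that $a$ equals $-h$ and $h$ on the two boundary circles, where $5\le h\le6$. If the action of $u$ is at most $e$, then $0$ is a regular value of $a$, and the slice at the level $0$ consists of $\varepsilon$-loops.
\end{lemma}

\begin{proof}
Identify $S$ conformally with $[-h,h]\times\R/l\Z$, for some $l>0$, with coordinates $(s,t)$ such that $f=a-s$ vanishes on the boundary. Let $v$ be the component of $\partial_su$ in $\xi$. The Cauchy--Riemann equations give
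$$\partial_su=a_s\,\partial_a-a_t\,X+v,\qquad \Delta a=d\lambda(\partial_su,\partial_tu).$$
Hence $|\Delta a|\le C(|v||\nabla a|+|v|^2)$. With $L^2$-norms on $S$, the action is $\norm{v}^2\le e$. Since $\Delta f=\Delta a$ and $|f|\le13$, we have
\begin{equation}\label{eq:one}
\norm{\nabla f}^2=-\int f\Delta a\le C\big(\norm{f\nabla a}\sqrt e+e\big).
\end{equation}
Integrating the divergence of $af^2\nabla a$ gives
$$\norm{f\nabla a}^2=-2\int af\,\nabla f\cdot\nabla a-\int af^2\Delta a\le C\big(\norm{f\nabla a}\norm{\nabla f}+\norm{f\nabla a}\sqrt e+e\big).$$
Thus $\norm{f\nabla a}\le C(\norm{\nabla f}+\sqrt e)$, and \eqref{eq:one} yields $\norm{\nabla f}^2\le Ce$. We conclude that
\begin{equation}\label{eq:L2}
\norm{\partial_su-\partial_a}^2\le Ce,\qquad\norm{f}^2\le Ce,
\end{equation}
the second inequality by Poincar\'e's inequality in the variable $s$. The constants do not depend on $l$.

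By \eqref{eq:L2}, the area of $u$ is at most $24l+Ce$. Monotonicity then bounds $l$ from below when $e$ is small. The area of $u$ on an embedded disc of radius $r$ is at most $C(r^2+e)$. The mean value inequality and elliptic regularity \cite[Lemma 4.3.1 and Appendix B]{MS} therefore bound the first two derivatives of $u$ uniformly on $\{|s|\le h-\frac12\}$. Together with \eqref{eq:L2}, this shows that $\partial_su-\partial_a$ and $f$ tend to zero uniformly on $\{|s|\le h-1\}$ as $e\to0$.

If $e<\hbar$, Lemma \ref{lem:tip} shows that $a$ does not vanish on the two remaining annuli, because $|a|\ge3$ on their boundaries. So along $\{a=0\}$ the gradient of $a$ is close to $\partial_s$, and $\partial_tu=J\partial_su$ is close to $X$. The lemma follows.
\end{proof}

\subsection{Cutting a curve into annuli}

The following notion covers both situations of Theorem \ref{thm:main}.

\begin{defi}
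A \textbf{marked curve} consists of a closed oriented surface $\hat\Sigma$, a finite set $Z$ meeting each of its components, a continuous function $a:\hat\Sigma\to[-\rho,\rho]$ with $0<\rho\le\infty$, and a $J$-holomorphic map $u:\{|a|<\rho\}\to\R\times M$ with first coordinate $a$. We require that
\begin{equation}\label{eq:max}
\min_{\partial S}a-1<a<\max_{\partial S}a+1\quad\text{on }S
\end{equation}
for every compact connected subsurface $S\subset\hat\Sigma\setminus Z$.
\end{defi}

A \emph{level circle} is a component of a regular level of $a$ in $(-\rho,\rho)$. It is \emph{essential} if it bounds no disc in $\hat\Sigma\setminus Z$. Distinct level circles are disjoint. Hence the essential ones fall into at most $3g+2|Z|$ isotopy classes in $\hat\Sigma\setminus Z$, where $g$ is the total genus. Two distinct circles in the same class bound an annulus in $\hat\Sigma\setminus Z$, see \cite{Ep}. We call \emph{exceptional} the values $\pm\rho$, the values of $a$ on $Z$, and the infimum and supremum of the levels of the circles in each class. Their number is bounded in terms of $g$ and $|Z|$.

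\begin{lemma}\label{lem:cut}
Let $c_0<c_1$ be regular values in $(-\rho,\rho)$ such that $[c_0-2,c_1+2]$ contains no exceptional value. Then every point $z$ with $c_0+1\le a(z)\le c_1-1$ lies in an annulus $S\subset\hat\Sigma\setminus Z$ bounded by a circle at the level $c_0$ and a circle at the level $c_1$.
\end{lemma}

\begin{proof}
The component $S_0$ of $\{c_0\le a\le c_1\}$ containing $z$ is disjoint from $Z$. Each inessential boundary circle of $S_0$ bounds a disc in $\hat\Sigma\setminus Z$. By \eqref{eq:max} this disc does not contain $z$, so it lies outside of $S_0$. Adding these discs to $S_0$, we obtain a connected subsurface $S\subset\hat\Sigma\setminus Z$ all of whose boundary circles are essential. Its boundary is not empty, since $Z$ meets each component of $\hat\Sigma$. By \eqref{eq:max}, the boundary meets both levels, and $c_0-1<a<c_1+1$ on $S$.

Let $\gamma$ be a boundary circle of $S$. Its isotopy class contains a circle $\gamma_+$ above the level $c_1+2$ and a circle $\gamma_-$ below the level $c_0-2$. Let $S_\pm\subset\hat\Sigma\setminus Z$ be annuli bounded by $\gamma$ and $\gamma_\pm$. By \eqref{eq:max}, the annulus $S_\pm$ is disjoint from $\gamma_\mp$. If $S_+$ and $S_-$ left $\gamma$ on the same side, each would then be contained in the other, which is impossible. So one of them leaves $\gamma$ on the side of $S$. That annulus contains $S$, because $S$ is disjoint from $\gamma_\pm$. Thus $S$ is a connected subsurface of an annulus with non-contractible boundary circles, and it is an annulus itself.
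\end{proof}

\begin{prop}\label{prop:bound}
Assume that $X$ is period-rigid, and let $m,\varepsilon>0$. There are $L=L(m)$ and $n=n(m,\varepsilon)$ such that the following holds for every marked curve whose genus, number of marked points, action and $\inf\ell$ are at most $m$. We have $\ell\le L$ at all regular values. Outside of $n$ intervals of length one, every level is regular and its slice consists of $\varepsilon$-loops.
\end{prop}

\begin{proof}
Let $e$ be given by Lemma \ref{lem:annulus}. Call $c\in(-\rho,\rho)$ \emph{quiet} if $[c-8,c+8]$ contains no exceptional value and the action over this interval is less than $e$. The levels that are not quiet are covered by $n(m,\varepsilon)$ closed intervals of length one. If $c$ is quiet, choose $h\in[5,6]$ such that $c\pm h$ are regular. By Lemma \ref{lem:cut} and \eqref{eq:max}, each point at the level $c$ lies in an annulus to which Lemma \ref{lem:annulus} applies after a translation. This proves the last claim.

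Now take for $\varepsilon$ the constant of Definition \ref{def:rigid}. Over each component of the complement of the $n$ intervals, the function $a$ is a proper submersion. So the level circles move there through $\varepsilon$-loops, and $\ell$ changes by a factor of at most $C$. There are at most $n+1$ such components, and across the $n$ intervals we use \eqref{eq:gron}. Starting from a level where $\ell\le m+1$, we obtain a bound for $\ell$ that depends only on $m$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:energy}}

It remains to find the marked points. Given $a:\hat\Sigma\to[-\rho,\rho]$, call \emph{peak} a component $K$ of a set $\{a\ge c\}$, with $c\in\frac12\Z$, such that $c+\frac12\le\max_Ka<c+1$. \emph{Valleys} are defined symmetrically. Distinct peaks are disjoint, and so are distinct valleys.

Let $Z$ consist of one point in each peak and each valley, together with the points where $a$ is infinite. Then $Z$ meets each component of $\hat\Sigma$, and \eqref{eq:max} holds. Indeed, suppose that $\max_Sa\ge\max_{\partial S}a+1$, and choose $c\in\frac12\Z$ with $c+\frac12\le\max_Sa<c+1$. The component of $\{a\ge c\}$ through a maximum point misses $\partial S$. So it is a peak contained in $S$, and $S$ meets $Z$. The lower bound is symmetric.

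For (b), let $\hat\Sigma$ be the closed surface obtained by adding a point to each end of the curve, and let $\rho=\infty$. By Lemma \ref{lem:tip} there are finitely many peaks and valleys, so we have a marked curve.

For (a), choose $\rho\in(R-1,R)$ such that $\pm\rho$ are regular values, and consider the part of the curve in $[-\rho,\rho]\times M$. Discard the components that miss $\{|a|\le R-3\}$, whose area is bounded by \eqref{eq:neck}. Cap off each boundary circle of the others with a disc on which $a$ is constant. This gives $\hat\Sigma$, of total genus at most $g$. A peak with maximum less than $\rho$ contains no cap, since otherwise it would be a whole component lying below $-\rho+1$. By Lemma \ref{lem:tip}, it has action at least $\hbar$. A peak with maximum $\rho$ contains a point at the level $\rho-\frac14$. By monotonicity, it has a definite amount of area in $\{a\ge R-3\}$. Valleys are treated in the same way, so \eqref{eq:neck} bounds $|Z|$ in terms of $E$. It also bounds the action and $\inf\ell$.

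In both cases Proposition \ref{prop:bound} applies and bounds the energy. Finally, by the Arzel\`a--Ascoli theorem, an $\varepsilon'$-loop of period at most $L$ is $\varepsilon$-close to a closed characteristic when $\varepsilon'$ is small enough. Applying the last claim of Proposition \ref{prop:bound} to $\varepsilon'$ gives the statements about slices. \qed

\section{Shears that spread paths}\label{s:shears}

This section takes place in $\R^2$. Fix once and for all
$$\tau=10^{-3},\qquad A=10^4,\qquad\eta=10^{-10}.$$
We consider horizontal and vertical shears of the form
\begin{align*}
H(x,y)&=\big(x+A\cos(2\pi y/\tau_H+\theta),\,y\big),\\
V(x,y)&=\big(x,\,y+A\cos(2\pi x/\tau_V+\theta')\big).
\end{align*}
The phases $\theta,\theta'$ are arbitrary, and $(\tau_H,\tau_V)$ is either $(\tau,\tau^2)$ or $(\tau^2,\tau)$. We allow both orders because inverting the shears and exchanging the coordinates turns one into the other.

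\begin{defi}
A path \textbf{crosses at} $q\in\R^2$ if it has a subpath in the rectangle $q+[-1,1]\times[-100,100]$ that joins the two vertical sides. An area-preserving homeomorphism $G$ of $\R^2$ is \textbf{almost linear} if for every $q$ we can write
$$G(q+d)-G(q)=\Psi_2\big(g\,\Psi_1(d)\big),$$
where $g\in SL(2,\R)$, and $\Psi_1,\Psi_2$ are continuous maps that move each point of the ball $\{|d|\le10A\}$ by at most $\eta$.
\end{defi}

No bound is imposed on $g$. This is essential, since we will have no control on the distortion of the flow between two pairs of shears.

\begin{lemma}\label{lem:steer}
Let $G$ be almost linear. If a path $c$ crosses at $q$, then $H\circ G\circ V\circ c$ crosses at every point $q'$ with $|q'-G(q)|\le1$.
\end{lemma}

\begin{proof}
Translations only change the phases, so we assume that $q=G(q)=0$. Replace $c$ by the subpath that crosses. Write the path $\Psi_1\circ V\circ c$ in the coordinates $(x,Y)=(x,y/A)$, and call it $z$. It is $\eta$-close to a path on which $x$ runs from $-1$ to $1$ and
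\begin{equation}\label{eq:sleeve}
|Y-\cos(2\pi x/\tau_V+\theta')|\le1/100 .
\end{equation}
In particular $|z|\le3/2$, and $z$ passes within $1/10$ of each of the four points $(\pm1,\pm1)$. So every linear form $l$ takes on $z$ a value at least $\frac9{10}|l|$ and a value at most $-\frac9{10}|l|$.

Write $g(x,AY)=(AP,Q)$, where $P$ and $Q$ are linear forms in $(x,Y)$ with determinant one, and put
$$F=P+\cos(2\pi Q/\tau_H+\theta).$$
We claim that $z$ has a subpath on which $|Q|\le12$, and on which $F$ takes both a value at least $\frac14$ and a value at most $-\frac14$. This implies the lemma. Indeed, pass to a subpath on which $F$ runs from $-\frac14$ to $\frac14$ without leaving that interval. There $|P|\le\frac54$, so $\Psi_2$ moves the points $(AP,Q)$ by at most $\eta$. Hence along the corresponding subpath of $H\circ G\circ V\circ c$ the first coordinate is within $10$ of $AF$, and the second has absolute value at most $13$. This subpath crosses at every point of the unit ball.

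Let us prove the claim. Suppose first that the norm of the form $Q$ is at least $8$. Write $P=\mu Q+P'$ with $P'$ orthogonal to $Q$. The norm of $P'$ is then at most $\frac18$, so $|P'|\le\frac12$ on $z$. Take a subpath on which $Q$ runs from $-1$ to $1$ without leaving $[-1,1]$. It contains a point where $\mu Q\ge0$ and the cosine equals $1$, and a point where $\mu Q\le0$ and the cosine equals $-1$. At these points $F\ge\frac12$ and $F\le-\frac12$, respectively.

Suppose now that the norm of $Q$ is at most $8$. Then $|Q|\le12$ on all of $z$. If the norm of $P$ is at least $3$, the claim is immediate. Otherwise the norm of $Q$ is at least $\frac13$, and $|P|\le\frac12$ on the disc $B$ of radius $\frac16$ around the origin. It suffices to find two points of $z$ in $B$ where the cosine in $F$ is at least $\frac34$ and at most $-\frac34$, respectively.

If $(\tau_H,\tau_V)=(\tau,\tau^2)$, then by \eqref{eq:sleeve} the path $z$ passes within $2\tau^2$ of every point of $B$. There are points within $3\tau$ of the origin where the cosine equals $1$ and $-1$. Moving them by $2\tau^2$ changes the cosine by at most $32\pi\tau<\frac14$.

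If $(\tau_H,\tau_V)=(\tau^2,\tau)$, choose two intervals in $[-2\tau,2\tau]$ on which $\cos(2\pi x/\tau+\theta')$ runs monotonically from $-\frac1{12}$ to $\frac1{12}$, and from $\frac1{12}$ to $-\frac1{12}$. They have the same length $l_0\ge\tau/40$. Subpaths of $z$ traversing them lie in $B$. Their displacement vectors are $(l_0,\frac16)$ and $(l_0,-\frac16)$, up to errors of at most $2\eta$ and $\frac1{40}$ in the two coordinates. If $Q=Q_1x+Q_2Y$, then along one of the two subpaths $Q$ varies by at least
$$|Q_1|(l_0-2\eta)+|Q_2|\Big(\frac16-\frac1{40}\Big)\ge\frac{\tau}{150}\ge\tau^2 .$$
So the cosine takes both values $\pm1$ on it.
\end{proof}

\begin{corollary}\label{cor:spread}
Let $c_0$ be a path that crosses at some point, and put $c_{j+1}=H_{j+1}\circ G_j\circ V_j\circ c_j$. Here $H_j,V_j$ are shears as above, with periods independent of $j$, and the maps $G_j$ are almost linear. Then $c_k$ crosses at some point and has diameter at least $2k-A$.
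\end{corollary}

\begin{proof}
Let $K_0$ consist of a point at which $c_0$ crosses, and let $K_{j+1}$ be the closed $1$-neighborhood of $G_j(K_j)$. By Lemma \ref{lem:steer}, the path $c_j$ crosses at every point of $K_j$. Since $G_j$ preserves area, the Brunn--Minkowski inequality shows that $K_k$ has area at least $\pi k^2$. So it has diameter at least $2k$, and each of its points is within $101$ of $c_k$.
\end{proof}

\section{Towers}\label{s:towers}

From now on $M$ has dimension three. We prepare the flow and choose the flow boxes in which the shears will be inserted. For $p\in M$, the \emph{normal disc} at $p$ is the image under the exponential map of a ball of small fixed radius in $\xi_p$.

\subsection{Closed orbits of short period}

Let $h_0$ be small in $C^{1,1}$ and smooth outside of a finite union $\Gamma$ of closed orbits of $X_{h_0}$. We write $X_0=X_{h_0}$ and $\omega_0=\omega_{h_0}$, and we denote by $\phi_t$ the flow of $X_0$.

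\begin{defi}
We say that $\Gamma$ is \textbf{of saddle type} if the following hold.
\begin{itemize}
\item[(S1)] There is an open neighborhood $\mathcal N$ of $\Gamma$ whose closure contains no complete orbit outside of $\Gamma$. Along each half-orbit in $\mathcal N\setminus\Gamma$, the linearized flow on $TM/X_0$ is unbounded.
\item[(S2)] There is $T_0$ with the following property. Let $p$ be close to $\Gamma$, and let $p'$ lie in the normal disc at $p$, at a small distance $d$ from $p$. Then for some $|t|\le T_0$ the orbit of $p'$, followed along that of $p$, meets the normal disc at $\phi_t(p)$ at distance at least $2d$ from the center.
\end{itemize}
\end{defi}

\begin{lemma}\label{lem:short}
Assume that $M$ is non-degenerate, and let $T>0$. There are $h_0$ and $\Gamma$ as above, with $h_0$ arbitrarily small in $C^{1,1}$, such that $\Gamma$ is of saddle type and every closed orbit of $X_0$ outside of $\Gamma$ has period greater than $T$.
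\end{lemma}

\begin{proof}
Let $\Gamma$ be the union of the finitely many closed orbits of $X$ of period at most $T+1$. Hyperbolic orbits are of saddle type, and near them we take $h_0=0$.

Near an elliptic orbit there are coordinates $(z,\theta)\in\R^2\times\R/\Z$ in which
$$\omega=dI\wedge d\varphi+dF\wedge d\theta,\qquad F=\vartheta I+O(|z|^3),$$
where $I=|z|^2/2$ and $\varphi$ is the polar angle. Choose a rational $p/q$ with $q\ge3$ such that $2\pi p/q$ is close to $\vartheta$, and then $\kappa>0$ such that $\kappa q^2$ is small. Let $F_1$ be the Hamiltonian that becomes $\kappa I\cos(q\varphi)$ in the frame rotating with the flow of $(2\pi p/q)I$. It is periodic in $\theta$ and homogeneous of degree two in $z$. Multiply $F_1-F$ by a cut-off function $\chi(|z|/r)$, with $r$ small. The result is small in $C^{1,1}$ and smooth away from the orbit. In a local collar built from the form $d\theta$, its graph carries the form $dI\wedge d\varphi+dF_1\wedge d\theta$ near the orbit. In our fixed collar, the same hypersurface is the graph of a function $h_0$ that is also small in $C^{1,1}$ and smooth away from the orbit.

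In the rotating frame, put $\varphi'=q\varphi/2$ and $I'=2I/q$. This is a bi-Lipschitz identification of the plane with a flat cone of angle $q\pi$. The Hamiltonian becomes $\frac{\kappa q}{2}I'\cos(2\varphi')$. So in flat charts the flow is $\mathrm{diag}(e^{\kappa't},e^{-\kappa't})$ for some $\kappa'>0$, which gives (S1). A geodesic of the cone is either a segment, or two segments meeting at the apex with angles at least $\pi$. The flow maps geodesics to geodesics. Hence the distance $d(t)$ between two orbits satisfies $d(t)+d(-t)\ge e^{\kappa't}d(0)$, which gives (S2).

Finally, $X_0-X$ has arbitrarily small Lipschitz norm. A closed orbit of $X_0$ of period at most $T$ is therefore close to an iterate of an orbit in $\Gamma$. The corresponding return map of $X_0$ is Lipschitz-close to a linear map without the eigenvalue $1$, so it has only one fixed point. The orbit thus belongs to $\Gamma$.
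\end{proof}

\subsection{Cheap shears}

We measure vectors in $TM/X_0\cong\xi$, and covectors vanishing on $X_0$, with the metric of $\xi$ rescaled so that its area form is $\omega_0$. These norms are equivalent to the ambient ones, uniformly for $h_0$ small in $C^{1,1}$. There is also a uniform constant $C_2$ that bounds the linearized flow for times $|t|\le1$.

\begin{defi}
Let $\epsilon,N>0$. A \textbf{tower} is an embedded flow box $\phi_{[0,N]}(D)\subset M\setminus\Gamma$, whose \emph{base} $D$ is a closed transverse disc, with the following data. There are flow-invariant coordinates $(x,y)$ with $\omega_0=dx\wedge dy$, and smooth functions $\alpha,\beta\ge0$ of the time $t\in[0,N]$, each of integral one. Their supports lie in $(0,N)$, that of $\alpha$ entirely before that of $\beta$, and
\begin{equation}\label{eq:cheap}
\alpha\,|dy|^2+\beta\,|dx|^2<\epsilon
\end{equation}
on the whole tower. The \emph{middle} of the tower is a chosen time between the two supports.
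\end{defi}

The next lemma is a simple two-dimensional case of Pugh's linear algebra argument, see \cite{PR}.

\begin{lemma}\label{lem:pugh}
For each $\epsilon>0$ there is $N\ge1$, independent of $h_0$, such that the following holds. Let $p\notin\Gamma$ be a point that is not periodic with period at most $N$, and fix a transverse surface through $p$. Then every disc in this surface that is sufficiently close to $p$ is the base of a tower.
\end{lemma}

\begin{proof}
By continuity, it suffices to obtain \eqref{eq:cheap} along the orbit of $p$. Let $|\cdot|_t$ be the norm at $\phi_t(p)$ of a covector transported from $p$. Choose $K>C_2^2\max(1,2/\epsilon)$, and then $N>3K^2/\epsilon$.

Suppose that $|\cdot|_t\ge K^{-1}|\cdot|_0$ for all $t\in[0,N]$. Since all these norms have the same determinant, also $|\cdot|_t\le K|\cdot|_0$. Take an orthonormal basis $(dx,dy)$ at $p$, and functions $\alpha,\beta\le3/N$.

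Otherwise there are $t_1\le N$ and an oriented orthonormal basis $(l,l')$ at $p$ with $|l|_{t_1}<1/K$. We have $t_1>2$ because $K>C_2^2$. Put $dx=\sqrt K\,l$ and $dy=l'/\sqrt K$. Then $|dy|_t^2\le C_2^2/K$ on $[0,1]$, and $|dx|_t^2\le C_2^2/K$ on $[t_1-1,t_1]$. Take $\alpha,\beta\le2$ supported in these two intervals.
\end{proof}

\subsection{Three families of towers}

Put $N_0=1000N$, and assume that $h_0$ and $\Gamma$ are given by Lemma \ref{lem:short} with $T=5N_0$. The following construction adapts the topological towers of \cite{BC}.

\begin{prop}\label{prop:towers}
There is a finite collection of pairwise disjoint towers, divided into three families, such that:
\begin{itemize}
\item[(T1)] for each $p\notin\mathcal N$ and each family, the segment $\phi_{[-N_0,N_0]}(p)$ meets the interior of a base of that family;
\item[(T2)] no orbit meets the boundaries of three distinct bases.
\end{itemize}
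\end{prop}

\begin{proof}
Choose finitely many transverse discs $U\subset M\setminus\Gamma$ for which the flow embeds $U\times[-2N_0,2N_0]$. We can choose them, together with closed discs $U'\subset\operatorname{int}U$, so that the sets $\phi_{(-1,1)}(U')$ cover $M\setminus\mathcal N$. We go through the pairs $(U,i)$, where $i\in\{1,2,3\}$, and for each pair we add finitely many bases to the family $i$. Each base will lie in some $\phi_s(U)$, so an orbit segment of length $2N_0$ meets it at most once. We maintain the following properties:
\begin{itemize}
\item[-] an orbit segment meeting two distinct bases has length greater than $N$, and greater than $10N$ if they are in the same family;
\item[-] countably many orbits meet two distinct boundary circles, and none meets three.
\end{itemize}
The first property makes the towers disjoint, and the second contains (T2).

Let $Y$ be the compact set of points $z\in U'$ whose segment $\phi_{(-N_0+1,N_0-1)}(z)$ misses the interiors of the bases of the family $i$ chosen so far. Such a segment meets these bases at most twice. Consider the nine intervals
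$$I_c=[100cN,\,100cN+80N],\qquad c=0,\dots,8.$$
For $z\in Y$, each $I_c$ contains a time $s$ that is at distance greater than $10N$ from the times at which the orbit of $z$ meets a base of the family $i$, and at distance greater than $N$ from the times at which it meets another base. Indeed, the first condition excludes a set of measure at most $40N$. Each of the other two families is met at most nine times within distance $N$ of $I_c$, so the second condition excludes a set of measure at most $36N$. The same $s$ works for all points in a neighborhood of $z$ in $U$. By Lemma \ref{lem:pugh}, we can assume that $\phi_s$ sends every disc in this neighborhood to the base of a tower.

Take a square lattice of small mesh $\mu$ in $U$, and color its points with nine colors $c$ according to their residues modulo three. Around each lattice point within $\mu$ of $Y$, place a round disc of radius in $(\mu,3\mu/2)$. The interiors of these discs cover $Y$, and discs of the same color are disjoint. If $\mu$ is small, a disc of color $c$ lies in one of the neighborhoods above, associated with a time $s\in I_c$. We add its image under $\phi_s$ to the family $i$. The first property still holds, because the intervals $I_c$ are at distance at least $20N$ from each other and $U\times[-2N_0,2N_0]$ is embedded.

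The radii are chosen one at a time. The holonomies of the flow between our discs form a countable set of local diffeomorphisms. By Sard's theorem, for almost every radius the new circle is transverse to all the holonomy images of the previous circles. For almost every radius it also avoids the countably many orbits that meet two previous circles. So the second property is preserved. Once all pairs $(U,i)$ have been treated, (T1) holds by the definition of $Y$.
\end{proof}

By (S1) and compactness, the points of a compact set disjoint from $\Gamma$ are within bounded flow time of $M\setminus\mathcal N$. Together with (T1), this has two consequences.
\begin{itemize}
\item[(T3)] Each point of a compact set disjoint from $\Gamma$ is within bounded flow time of the interior of a base of each family.
\item[(T4)] There is $T_1$ with the following property. If an orbit segment meets no base of some family, then its points at time distance greater than $T_1$ from its endpoints lie in $\mathcal N$ and in no tower.
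\end{itemize}

\section{Energy bounds are open and generic}\label{s:final}

We now insert the shears of Section \ref{s:shears} in the towers, and prove that the resulting flow is period-rigid.

\subsection{The perturbation}\label{ss:pert}

Let $0<r_1<r_2<r_3=1$ be numbers to be fixed in Proposition \ref{prop:limit}, and let $\delta>0$ be small. On a tower of the family $i$, put $\delta_i=r_i\delta$ and
$$k_\delta=\frac{A\,\delta_i^2}{2\pi}\,b_\delta(x,y)\left(\tau\,\alpha(t)\sin\frac{2\pi y}{\tau\delta_i}-\tau^2\beta(t)\sin\frac{2\pi x}{\tau^2\delta_i}\right).$$
Here $b_\delta$ is a function with values in $[0,1]$ and support in the interior of the base. It equals $1$ at distance at least $\sqrt\delta$ from the boundary, and its derivatives of order $j\le2$ are $O(\delta^{-j/2})$. Outside of the towers we put $k_\delta=0$.

As $\delta\to0$, the only terms in the second derivative of $k_\delta$ that do not tend to zero are bounded multiples of $\alpha\,dy\otimes dy$ and $\beta\,dx\otimes dx$. By \eqref{eq:cheap},
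\begin{equation}\label{eq:size}
\limsup_{\delta\to0}\norm{k_\delta}_{C^2}\le C\epsilon,
\end{equation}
where $C$ depends only on $A$, $\tau$ and the geometry of the collar.

Let $X_\delta=X_{h_0+k_\delta}$. By \eqref{eq:Xh}, the difference $\zeta=X_\delta-X_0$ lies in $\xi$ and satisfies $\iota_\zeta\omega_0|_\xi=dk_\delta|_\xi+O(\delta^2)$. Since $\partial_tk_\delta=O(\delta^2)$, the equations of $X_\delta$ in a tower of the family $i$ are
\begin{equation}\label{eq:ode}
\frac{dx}{dt}=\delta_i\,b_\delta A\,\alpha\cos\frac{2\pi y}{\tau\delta_i}+o(\delta),\qquad
\frac{dy}{dt}=\delta_i\,b_\delta A\,\beta\cos\frac{2\pi x}{\tau^2\delta_i}+o(\delta).
\end{equation}

\subsection{Limit systems along an orbit}

We study $X_\delta$ at distance $O(\delta)$ from an orbit of $X_0$. Let $p\notin\Gamma$, and let $\Pi=T_pM/X_0$. The linearized flow identifies $\Pi$ with the corresponding plane at $\phi_t(p)$, which gives a family of norms $|\cdot|_t$ on $\Pi$. For each passage of the orbit of $p$ through a tower, the differentials of $x$ and $y$ define linear coordinates on $\Pi$, which we still call $(x,y)$.

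\begin{defi}
A \textbf{limit system} at $p$ is a time-dependent vector field on $\Pi$ that vanishes between the passages, and that during a passage through a tower of the family $i$ has the form
$$\dot x=r_i\,bA\,\alpha\cos\Big(\frac{2\pi y}{\tau r_i}+\theta\Big),\qquad \dot y=r_i\,bA\,\beta\cos\Big(\frac{2\pi x}{\tau^2r_i}+\theta'\Big).$$
The constants $\theta,\theta'$ and $b\in[0,1]$ depend on the passage. We require that $b=1$ if the orbit enters through the interior of the base.
\end{defi}

\begin{prop}\label{prop:limit}
Let $\mathcal N_1$ be an open neighborhood of $\Gamma$. There are $r_1,r_2$ and $R_0$ with the following property. For every limit system at a point $p\notin\mathcal N_1$ and every $R_1>0$, there is $T$ such that each path in $\Pi$ of diameter at least $R_0$ for $|\cdot|_0$ is carried, at some time $|t|\le T$, to a path of diameter greater than $R_1$ for $|\cdot|_t$.
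\end{prop}

\begin{proof}
By (T2), there is a family $i$ whose boundary circles are not met by the orbit of $p$. Number consecutively the passages of the orbit through the towers of this family. At each of them we use the coordinates $(x/r_i,y/r_i)$. In these coordinates, the $j$-th passage acts by a shear $H_j$ before the middle and by a shear $V_j$ after it, with $(\tau_H,\tau_V)=(\tau,\tau^2)$. Let $G_j$ be the map from the end of the $j$-th passage to the beginning of the next one. It preserves area.

We claim that $G_j$ and $G_j^{-1}$ are almost linear if $r_1/r_2$ and $r_2$ are small enough, depending only on the towers. By (T4), we can write
$$G_j=\Phi_2\circ g_0\circ\Phi_1,$$
where $g_0\in SL(2,\R)$ is the change of coordinates between the two passages. The map $\Phi_1$ is the composition of the shears met within time $T_1$ of the first passage, written in the coordinates of that passage. The map $\Phi_2$ is the composition of the remaining ones, which are met within time $T_1$ of the second passage, written in the coordinates of the second.

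Each $\Phi_k$ is thus a composition of a bounded number of area-preserving maps of the form $d\mapsto r\,S(d/r)$. Here $r=r_{i'}/r_i$ for some $i'\ne i$, and $S-\mathrm{id}$ is bounded in $C^2$ by a constant depending only on the towers. If $r$ is small, such a map is uniformly close to the identity. If $r$ is large, then on every ball of a given radius it is close to an area-preserving affine map with bounded linear part. Hence, given $q$ and writing $q_2=g_0\Phi_1(q)$, there are bounded $g_1,g_2\in SL(2,\R)$ such that
$$\Psi_1(d)=g_1^{-1}\big(\Phi_1(q+d)-\Phi_1(q)\big),\qquad\Psi_2(d)=\Phi_2(q_2+g_2^{-1}d)-\Phi_2(q_2)$$
are $\eta$-close to the identity for $|d|\le10A$. We have $G_j(q+d)-G_j(q)=\Psi_2(g_2g_0g_1\Psi_1(d))$, as required. The same argument applies to $G_j^{-1}$, which proves the claim and fixes $r_1,r_2$.

By (T3), the middle of one of the numbered passages occurs within a time of $p$ that is bounded in terms of $\mathcal N_1$. Over bounded times the flow of the limit system is uniformly bi-Lipschitz. So if $R_0$ is large, the image of our path at that middle has diameter at least $2$ in the supremum norm. It then has a subpath that lies in a square of side $2$ and joins two opposite sides. Reversing time and exchanging the coordinates if necessary, which Section \ref{s:shears} allows, we assume that these are the vertical sides. The path then crosses at some point.

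If there are infinitely many later passages, Corollary \ref{cor:spread} shows that the diameter at their middles tends to infinity, uniformly in the path. The coordinate norms there are uniformly equivalent to $|\cdot|_t$, since there are finitely many towers. This proves the proposition in this case.

Otherwise, by Corollary \ref{cor:spread} the path crosses at some point $q$ at the middle of the last passage. By (T4), the orbit then meets only a bounded number of further towers and eventually stays in $\mathcal N$. The composition of the shears in these towers has the form of $\Phi_1$ above. As at the start of the proof of Lemma \ref{lem:steer}, the path $\Psi_1\circ V\circ c$ built from the crossing subpath $c$ has width at least $1$ in every direction. So after all these shears, the path has width bounded below in every direction. By (S1) the norms $|\cdot|_t$ are unbounded as $t\to\infty$. Hence the diameter exceeds $R_1$ at a later time that does not depend on the path.
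\end{proof}

\subsection{Proof of the main theorem}

Choose an open neighborhood $\mathcal N_1$ of $\Gamma$ in which (S2) applies, and so small that $\phi_{[-T_0,T_0]}(\mathcal N_1)$ stays at positive distance from the towers. Let $r_1,r_2,R_0$ be given by Proposition \ref{prop:limit}.

\begin{prop}\label{prop:confine}
The vector field $X_\delta$ is period-rigid for all sufficiently small $\delta$.
\end{prop}

\begin{proof}
Let $(c_s)$ be a homotopy of $\delta^2$-loops of $X_\delta$. The normal discs along $c_0$ form an immersed tube of uniform radius, and all our loops are transverse to these discs. As long as the homotopy stays in the tube, we can parametrize $c_s$ so that $c_s(t)$ lies in the normal disc at $c_0(t)$. We claim that there is $R$ such that, for small $\delta$, the distance from $c_s(t)$ to $c_0(t)$ never reaches $R\delta$. The periods of $c_s$ and $c_0$ then differ by a factor $1+O(\delta)$, and the proposition follows.

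Suppose that the claim fails for a given $R$ along a sequence $\delta\to0$. Stopping each homotopy at the first moment when the distance reaches $R\delta$, we may assume that
\begin{equation}\label{eq:first}
\operatorname{dist}(c_s(t),c_0(t))\le R\delta\quad\text{for all }s\in[0,1],\ t\in\R,
\end{equation}
with equality at $(s,t)=(1,0)$. Over bounded times, each $c_s$ is within $O(\delta^2)$ of an orbit of $X_\delta$. If $c_0(0)\in\mathcal N_1$, then $X_\delta=X_0$ near $c_0([-T_0,T_0])$, and (S2) contradicts \eqref{eq:first} for small $\delta$. So after passing to a subsequence, $c_0(0)$ converges to a point $p\notin\mathcal N_1$.

The field $X_0$ is smooth along the orbit of $p$. Take flow box coordinates $(z,t)$ along any bounded piece of this orbit, with $z$ in a neighborhood of the origin in $\Pi$. Write the loop $c_s$ as a graph $z=z_s(t)$, and put
$$\zeta_s(t)=\frac{z_s(t)-z_0(0)}{\delta}.$$
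These functions are bounded on bounded time intervals. At each passage through a tower, the functions $x/\delta_i$ and $y/\delta_i$ along $c_s$ equal their values at $z_0(0)$, plus the linear coordinates of $\zeta_s/r_i$, plus $o(1)$. The function $b_\delta$ varies by $o(1)$ over distances $O(\delta)$. By a diagonal argument, we can assume that at every passage the phases determined by $z_0(0)$ converge modulo $2\pi$, and that the values of $b_\delta$ converge. The limit of the latter is $1$ if the orbit of $p$ enters through the interior of the base. By \eqref{eq:ode}, we obtain a limit system at $p$ with the following property: on each bounded time interval, $\zeta_s(t)$ is within $o(1)$ of the solution starting at $\zeta_s(0)$, uniformly in $s$.

By \eqref{eq:first}, there is a constant $C_3$, depending only on the comparison between our norms, such that the following holds. The path $s\mapsto\zeta_s(0)$ has diameter at least $R/C_3$ for $|\cdot|_0$. For each $T$, once $\delta$ is small, the path $s\mapsto\zeta_s(t)$ has diameter at most $C_3R$ for $|\cdot|_t$ whenever $|t|\le T$. If $R=C_3R_0$, this contradicts Proposition \ref{prop:limit} with $R_1=2C_3R$. So the claim holds for this value of $R$.
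\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dense}]
Openness is Lemma \ref{lem:open}. For density, by \cite{Rob} it suffices to approximate a non-degenerate hypersurface $M$. Given a small $\epsilon>0$, take $N$ from Lemma \ref{lem:pugh}. Take $h_0$ from Lemma \ref{lem:short}, with $T=5N_0$ and $\norm{h_0}_{C^{1,1}}\le\epsilon$, and take the towers of Proposition \ref{prop:towers}. For small $\delta$, the function $h=h_0+k_\delta$ has $C^{1,1}$-norm at most $C\epsilon$ by \eqref{eq:size}, and $X_h$ is period-rigid by Proposition \ref{prop:confine}.

Mollifying $h$, we obtain smooth functions that converge to $h$ in $C^1$ and have $C^2$-norm at most $C'\epsilon$. The constants $C$ and $C'$ do not depend on $\epsilon$. By Lemma \ref{lem:open}, the graphs of these functions are eventually period-rigid.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:nondeg}]
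Let $\mathcal U$ be the set of period-rigid hypersurfaces, and apply Theorems \ref{thm:energy} and \ref{thm:dense}. Since $\mathcal U$ is open, its non-degenerate elements are dense in it by \cite{Rob}. Such an element has finitely many closed characteristics of period below any given bound. Far along an end of a curve, the slices vary continuously and approach this finite set, so they converge to one of its members.
\end{proof}

\appendix

\section{Long necks around unstable hypersurfaces}

Without stability, a cylindrical structure is not tamed by every form $\omega+d(\psi(a)\lambda)$ with $\psi$ small and increasing. It is tamed by suitable ones, as in the neck stretching constructions of \cite{FH,Pr1}. We include the computation in order to justify \eqref{eq:neck}.

\begin{lemma}\label{lem:neck}
Let $J$ be cylindrical. There are a constant $C_1$ and, for arbitrarily large $R$, embeddings of $[-R,R]\times M$ in the collar of the form $(a,p)\mapsto(\psi(a),p)$, with $\psi'>0$, such that
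$$\Omega\ge\tfrac12\,\omega+\tfrac12\,\psi'\sigma$$
on $J$-complex lines, and $\psi'\ge2/C_1$ for $|a|\ge R-3$.
\end{lemma}

\begin{proof}
Fix $0<\nu_1<\min(\nu_0,1)$ with $2C_0^2\nu_1\le1/16$. For $0<\mu\le\nu_1/16$, let $\psi$ solve
$$\psi'=2C_0^2\psi^2+\mu,\qquad\psi(0)=0,$$
and define $R$ by $\psi(R)=\nu_1$. Then $R\to\infty$ as $\mu\to0$, and $\psi'\le\nu_1/8$ on $[-R,R]$. In particular, for $|a|\ge R-3$ we have $|\psi|\ge\nu_1/2$, and hence $\psi'\ge C_0^2\nu_1^2/2$.

The pullback of $\Omega$ is $(1-\psi')\omega+\psi'\sigma+\psi\,d\lambda$. By \eqref{eq:dl}, on complex lines we have
$$|\psi\,d\lambda|\le\tfrac14\,\omega+C_0^2\psi^2\sigma\le\tfrac14\,\omega+\tfrac12\,\psi'\sigma .$$
Since $\psi'\le\frac14$, the stated inequality follows.
\end{proof}

Tame complex structures on a symplectic vector space form a contractible set. So $J$ extends from each of these necks to an $\Omega$-tame almost complex structure on $W$, and stretchings of arbitrarily large length exist.

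\begin{thebibliography}{99}

\bibitem{AA} S. Aubry, G. Abramovici. \emph{Chaotic trajectories in the standard map. The concept of anti-integrability}. Physica D 43 (1990), 199--219.

\bibitem{BC} C. Bonatti, S. Crovisier. \emph{R\'ecurrence et g\'en\'ericit\'e}. Invent. Math. 158 (2004), 33--104.

\bibitem{BEHWZ} F. Bourgeois, Y. Eliashberg, H. Hofer, K. Wysocki, E. Zehnder. \emph{Compactness results in symplectic field theory}. Geom. Topol. 7 (2003), 799--888.

\bibitem{C} R. Cardona. \emph{Stability is not open or generic in symplectic four-manifolds}. arXiv:2305.13158.

\bibitem{CEP} R. Cardona, O. Edtmair, R. Prasad. \emph{KAM splittings and equidistributed periodic orbits for stable hypersurfaces}. arXiv:2609.25465.

\bibitem{CG} R. Cardona, F. Gironella. \emph{Non-density results in high dimensional stable Hamiltonian topology}. arXiv:2407.01357.

\bibitem{CFP} K. Cieliebak, U. Frauenfelder, G. P. Paternain. \emph{Stability is not open}. Ann. Inst. Fourier 60 (2010), 2449--2459.

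\bibitem{CM} K. Cieliebak, K. Mohnke. \emph{Compactness for punctured holomorphic curves}. J. Symplectic Geom. 3 (2005), 589--654.

\bibitem{CV} K. Cieliebak, E. Volkov. \emph{First steps in stable Hamiltonian topology}. J. Eur. Math. Soc. 17 (2015), 321--404.

\bibitem{CGP} D. Cristofaro-Gardiner, R. Prasad. \emph{Low-action holomorphic curves and invariant sets}. Preprint, 2024.

\bibitem{EGH} Y. Eliashberg, A. Givental, H. Hofer. \emph{Introduction to symplectic field theory}. Geom. Funct. Anal., Special Volume (2000), 560--673.

\bibitem{Ep} D. B. A. Epstein. \emph{Curves on 2-manifolds and isotopies}. Acta Math. 115 (1966), 83--107.

\bibitem{FH} J. W. Fish, H. Hofer. \emph{Feral curves and minimal sets}. Ann. of Math. 197 (2023), 533--738.

\bibitem{FH2} J. W. Fish, H. Hofer. \emph{Exhaustive Gromov compactness for pseudoholomorphic curves}. Ast\'erisque 415 (2020), 87--112.

\bibitem{FH3} J. W. Fish, H. Hofer. \emph{Almost existence from the feral perspective and some questions}. Ergodic Theory Dynam. Systems 42 (2022), 792--834.

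\bibitem{HZ} H. Hofer, E. Zehnder. \emph{Symplectic invariants and Hamiltonian dynamics}. Birkh\"auser, 1994.

\bibitem{HT} M. Hutchings, C. H. Taubes. \emph{The Weinstein conjecture for stable Hamiltonian structures}. Geom. Topol. 13 (2009), 901--941.

\bibitem{Ka} H. Kato. \emph{Continuum-wise expansive homeomorphisms}. Canad. J. Math. 45 (1993), 576--598.

\bibitem{MS} D. McDuff, D. Salamon. \emph{$J$-holomorphic curves and symplectic topology}. Second edition, American Mathematical Society, 2012.

\bibitem{PP} J. Palis, C. Pugh. \emph{Fifty problems in dynamical systems}. Lecture Notes in Math. 468, Springer, 1975, 345--353.

\bibitem{Pr1} R. Prasad. \emph{Invariant probability measures from pseudoholomorphic curves II: Pseudoholomorphic curve constructions}. arXiv:2109.00106.

\bibitem{Pr2} R. Prasad. \emph{High-dimensional families of holomorphic curves and three-dimensional energy surfaces}. arXiv:2405.01106.

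\bibitem{PR} C. Pugh, C. Robinson. \emph{The $C^1$ closing lemma, including Hamiltonians}. Ergodic Theory Dynam. Systems 3 (1983), 261--313.

\bibitem{Rob} R. C. Robinson. \emph{Generic properties of conservative systems}. Amer. J. Math. 92 (1970), 562--603.

\bibitem{Si} J.-C. Sikorav. \emph{Some properties of holomorphic curves in almost complex manifolds}. In: Holomorphic curves in symplectic geometry, Progr. Math. 117, Birkh\"auser, 1994, 165--189.

\end{thebibliography}

\end{document}
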